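\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\gm}{{\mathbb G}_{\bf m}}
\newcommand{\K}{{\mathbf K}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Br}{\operatorname{Br}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Vector bundles on contractible affine sixfolds}}
\author{Claude}
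\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The generalized Serre problem asks whether every algebraic vector bundle on a topologically contractible smooth complex affine variety is trivial. We show that the answer is no in every dimension $\geq 6$ and in every rank $\geq 2$; the bound on the rank is sharp. The examples are explicit rational hypersurfaces in $\A^7$, defined over $\Q$. They carry non-trivial, stably trivial bundles of ranks $2$ and $3$, and bundles of rank $4$ that are not stably trivial. The number of bundles in each rank is unbounded as the sixfold varies. All these bundles come from $3$-torsion cycles that singular cohomology does not see. We detect the cycles by an unramified class of degree four, and prove that this class is non-zero by a $3$-adic estimate.
\end{abstract}

\section{Introduction}
This paper concerns algebraic vector bundles on smooth complex affine varieties $X$ for which the manifold $X(\cplx)$ is contractible; we call these \emph{topologically contractible}. Topological vector bundles on such a variety are trivial, and by Grauert's theorem so are holomorphic ones. For affine space, the Quillen--Suslin theorem gives the same conclusion for algebraic bundles. The \emph{generalized Serre problem} (\cite{Za} \S 8, \cite{AD} \S 4, \cite{AO} Question 6) asks whether algebraic bundles are trivial on every such $X$. We give counterexamples of dimension six.

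\subsubsection*{Positive results}
Line bundles on a topologically contractible smooth variety are trivial, by a theorem of Gurjar (see \cite{AO}). In dimension $\leq 2$ all bundles are trivial; this rests on the rationality theorem of Gurjar and Shastri (\cite{GS}, see also \cite{AD} Proposition 4.1). Various Koras--Russell threefolds were treated by Murthy, by Hoyois--Krishna--{\O}stv{\ae}r and by Syed (see \cite{Sy}), and Liu and Roy \cite{LR} recently settled the problem for all \emph{rational} threefolds.

In any dimension, bundles on an $\aone$-contractible smooth affine variety are trivial \cite{Mo,AHW1}. Asok and Doran \cite{AD} showed that affineness is essential here, by constructing quasi-affine $\aone$-contractible varieties with arbitrarily many non-trivial bundles. Their bundles are stably trivial, and they arise by deleting a subset of codimension two from an affine variety.

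\subsubsection*{Negative results}
Let $n$ be a prime with $n\equiv 5 \pmod 6$. Define polynomials in $s,t,u,v$ by
\begin{align*}
\Delta&=t^2-4s^3,\\
N&=1-3(su^2+tuv+s^2v^2)+tu^3+6s^2u^2v+3stuv^2+(t^2-2s^3)v^3,\\
F&=s^{2n+3}\,\Delta^{n-1}\,N^{2n-1}.
\end{align*}
Let $X_n\subset\A^7$ be the hypersurface, in the coordinates $s,t,u,v,x,y,z$, given by
\begin{equation}\label{eq:X}
\frac{(1+xF)^2+(yF)^3+(zF-1)^n}{F}=1.
\end{equation}
The left side is a polynomial. The first case is $n=5$, where $F=s^{13}\Delta^4N^9$.

\begin{thm}\label{thm:main}
Let $c\geq 1$ be the number of odd integers $j$ with $0<9j<2n$.
\begin{itemize}
\item[i)] $X_n$ is a smooth, rational, topologically contractible affine variety of dimension $6$.
\item[ii)] The groups $CH^4(X_n)\otimes\Z_{(3)}$ and $\widetilde K_0(X_n)\otimes\Z_{(3)}$ are isomorphic, and are $\FF_3$-vector spaces of dimension at least $c$.
\item[iii)] In every rank $\geq 4$, there are at least $3^c$ vector bundles on $X_n$ no two of which are stably isomorphic.
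\item[iv)] In each of the ranks $2$ and $3$, there are at least $3^c$ pairwise non-isomorphic, stably trivial vector bundles on $X_n$.
\end{itemize}
\end{thm}

The number $c$ tends to infinity with $n$. Taking products with affine spaces, we obtain the following.

\begin{cor}\label{cor:main}
For all integers $d\geq 6$ and $M\geq 1$, there is a smooth, rational, topologically contractible affine variety of dimension $d$ that has at least $M$ non-isomorphic vector bundles in every rank $\geq 2$.
\end{cor}

We do not settle the problem in dimensions $3$, $4$ and $5$.

\subsubsection*{Outline of the argument}
The variety $X_n$ maps to $\A^4$, and its general fiber is a Brieskorn surface. The fibers over $\{F=0\}$ are filled in by an affine modification of the kind used by tom Dieck and Petrie \cite{tDP} (see also \cite{KZ}). In \S\ref{s:geometry} we express the $3$-local cohomology of $X_n$, both singular and motivic, in terms of a summand $\Phi$ of the motive of a smooth affine fourfold. A sign computation for the symmetric group $S_3$ shows that $\Phi$ has no singular cohomology. This is the main step in proving contractibility.

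In \S\ref{s:unramified} we show that $\Phi$ nevertheless has unramified cohomology in degree four, and hence torsion cycles of codimension three. For the relation between these two invariants on projective varieties, see Voisin \cite{Voi}. Our class is non-zero because it has a non-zero logarithmic differential modulo $3$. This way of detecting classes at the generic point is due to Bloch and Esnault \cite{BE}, who assume ordinary reduction. Our curves need not be ordinary, so we estimate the differentials using Raynaud's group schemes \cite{Ra}. In \S\ref{s:bundles} we pass from cycles to vector bundles.

\subsubsection*{Conventions and Definitions}
Varieties are over $\cplx$. We fix $n$ and put $X=X_n$ and $m=2n$, so that $m=3l+1$ for an integer $l$. We fix a primitive cube root of unity $\zeta$, and use it to identify $\mu_3$ with $\Z/3$.

Singly graded cohomology is singular, \'etale or Galois cohomology. For $Y$ smooth and connected, $H^i_{nr}(Y,-)$ is the group of classes in $H^i(\cplx(Y),-)$ with zero residue along every prime divisor of $Y$; nothing is required at infinity. We write $M(Y)$ for the Voevodsky motive and $H^{a,b}$ for motivic cohomology \cite{MVW}. \emph{Unless indicated otherwise, both have coefficients in $\Z_{(3)}$.} A tilde denotes the quotient by the cohomology of $\Spec\cplx$.

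We use the norm residue theorem \cite{Voe}, along with two of its standard consequences for smooth $Y$. First, $H^{a,b}(Y,\Z/3)\to H^a(Y,\Z/3)$ is injective for $a\leq b+1$. Second, there is a natural exact sequence
\begin{equation}\label{eq:BL}
H^4(Y,\Z/3)\longrightarrow H^4_{nr}(Y,\Z/3)\longrightarrow H^{5,3}(Y,\Z/3).
\end{equation}

\section{The sixfold and its cohomology}\label{s:geometry}

\subsubsection*{The fibration over $\A^4$}
Let $\pi:X\to\A^4$ be the projection to $(s,t,u,v)$. Put $U=\{F\neq 0\}$, $Z=\{F=0\}$ and $X^\circ=\pi^{-1}(U)$. Over $Z$, equation \eqref{eq:X} reads $2x+nz=1$, so $\pi^{-1}(Z)\cong Z\times\A^2$. Over $U$ we may use the coordinates $P=1+xF$, $Q=yF$, $R=zF-1$, and then
\[
X^\circ=\{P^2+Q^3+R^n=F\}\subset U\times\A^3 .
\]
By the Jacobian criterion $\pi$ is smooth. Its fibers are connected, so $X$ is a smooth connected sixfold. Let $\epsilon$ be the involution $P\mapsto -P$ of $X^\circ$. A superscript ``$-$'' will denote the $(-1)$-eigenspace of $\epsilon$.

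\begin{lem}\label{lem:open}
Let $H$ be singular or motivic cohomology, with any coefficients. Then $\widetilde H(X)$ is isomorphic to the cokernel of $\pi^*:H(U)\to H(X^\circ)$. If $2$ is invertible in the coefficients, this cokernel is $H(X^\circ)^-$.
\end{lem}

\begin{proof}
Pull-back by $\pi$ maps the localization sequence of $(\A^4,Z)$ to that of $(X,Z\times\A^2)$. It is an isomorphism on the terms with support, which are Borel--Moore homology groups or higher Chow groups. Since $H(\A^4)\to H(X)$ is split injective, we get short exact sequences
\[
0\longrightarrow H(\A^4)\longrightarrow H(X)\oplus H(U)\longrightarrow H(X^\circ)\longrightarrow 0 .
\]
This proves the first claim. The second holds because $X^\circ/\epsilon=U\times\A^2$.
\end{proof}

\subsubsection*{A Galois cover}
Consider the smooth connected affine curve and surface
\begin{align*}
C&=\{(e,\delta)\in\gm^2:\ \delta^n=e^3-e^{-3}\},\\
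T&=\{(x_1,x_2,x_3,\nu)\in\gm^4:\ x_1+x_2+x_3=3,\ \nu^m=x_1x_2x_3\}.
\end{align*}
Define coordinates $a',b'$ on the plane $x_1+x_2+x_3=3$ by $x_i=1+\zeta^{i-1}a'+\zeta^{1-i}b'$. The group $S_3=\langle\sigma,\iota\rangle$ acts on $C$ and on $T$ by
\begin{align*}
\sigma(e,\delta)&=(\zeta e,\delta), & \sigma(a',b',\nu)&=(\zeta a',\zeta^{-1}b',\nu),\\
\iota(e,\delta)&=(e^{-1},-\delta), & \iota(a',b',\nu)&=(b',a',\nu).
\end{align*}
On $T$ this is the permutation action on the $x_i$, with $\iota$ fixing $x_1$. Let $S_3$ act trivially on a further factor $\gm$ with coordinate $\lambda$, and let $(g_1,g_2)\in\mu_m^2$ act on $\gm\times C\times T$ by
\[
(\lambda;\,e,\delta;\,x_i,\nu)\longmapsto(g_1^n\lambda;\ g_1^ne,\,g_1\delta;\ x_i,\,g_2\nu).
\]
Together these give a faithful action of $S_3\times\mu_m^2$.

\begin{lem}\label{lem:cover}
There is a finite \'etale Galois cover $\gm\times C\times T\to U$ with group $S_3\times\mu_m^2$, on which $F=s^{6n}w^{-m}$ for $w=\lambda\delta^{1-n}\nu^{1-m}$. The function $w$ is $S_3$-invariant, and $(g_1,g_2)$ multiplies it by $g_1g_2$.
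\end{lem}

\begin{proof}
Put $a=\lambda e$ and $b=\lambda e^{-1}$, and define $s,t,u,v$ by
\[
s=ab,\qquad t=a^3+b^3,\qquad a'=ua+vb^2,\qquad b'=ub+va^2 .
\]
The linear system for $u,v$ has determinant $a^3-b^3=\lambda^3\delta^n$, which is a unit. The four functions are invariant under $S_3\times\mu_m^2$, and expanding gives
\[
s=\lambda^2,\qquad \Delta=\lambda^6\delta^{m},\qquad N=1+a'^3+b'^3-3a'b'=x_1x_2x_3=\nu^m .
\]
Conversely, starting from $U$, one recovers $\gm\times C\times T$ by adjoining $(a,b)$, $\lambda$, $\delta$ and $\nu$ in turn. These are finite \'etale covers of degrees $6$, $2$, $n$ and $m$. The total degree $6m^2$ is the order of the group, so the cover is Galois. The assertions about $w$ follow from the displayed formulas.
\end{proof}

Since $\sigma$ acts freely on $C$, the quotient
\[
B=(C\times T)/\langle\sigma\rangle
\]
is a smooth affine threefold. It is a bundle with fiber $T$ over $C'=C/\langle\sigma\rangle$. The abelian group $A=\langle\iota\rangle\times\mu_m^2$ acts faithfully on $B$, and its order is prime to $3$. Set
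\[
\Gamma=\{p^2+r^n=1\}\subset\A^2,\qquad \Sigma'=\{p^2+wq^3+r^n=1\}\subset\A^4,\qquad \Sigma=\Sigma'\cap\{w\neq0\}.
\]
These varieties are smooth. Let $\iota$ act trivially on them, and let $(g_1,g_2)$ act through $g=g_1g_2$ by
\[
(p,q,r,w)\longmapsto(g^np,\ g^lq,\ g^2r,\ gw).
\]
In Lemma \ref{lem:cover} we may use $w$ in place of $\lambda$ as the coordinate on $\gm$. The substitution $p=Pw^ns^{-3n}$, $q=Qw^ls^{-2n}$, $r=Rw^2s^{-6}$ then gives
\begin{equation}\label{eq:quot}
U=(B\times\gm)/A,\qquad X^\circ=(B\times\Sigma)/A,
\end{equation}
with $A$ acting freely. The involution $\epsilon$ lifts to $p\mapsto-p$, which commutes with $A$.

\subsubsection*{A motive without singular cohomology}
Let $\Phi$ be the direct summand of $M(B\times\Gamma)$ on which $A$ acts trivially and $\epsilon$ acts by $-1$. For any cohomology theory with $\Z_{(3)}$-linear values, the cohomology of $\Phi$ means the corresponding summand of the cohomology of $B\times\Gamma$.

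\begin{lem}\label{lem:phi}
We have $H^*(\Phi,\Z/3)=0$, and the identity of $\Phi$ is killed by a power of $3$.
\end{lem}

\begin{proof}
The elements $\epsilon_1=(-1,1)$ and $\epsilon_2=(1,-1)$ of $\mu_m^2$ act on $\Gamma$ as $\epsilon$ does. Hence $\Phi$ is a summand of $\Psi\otimes M(\Gamma)$, where $\Psi$ is the summand of $M(B)$ on which $\iota=1$ and $\epsilon_1=\epsilon_2=-1$. Call the $(-1)$-eigenspace of $\epsilon_1$ (for $C'$) or of $\epsilon_2$ (for $T$) the \emph{odd part}. The following two facts hold both for cohomology with $\Z/3$-coefficients and for motives with $\Q$-coefficients. In both settings, translation by $-1$ on $\gm$ acts as the identity.

(a) \emph{$S_3$ acts on the odd part of $T$ by the sign character.} Indeed, $T/\iota$ is the torus with coordinates $x_1,\nu$, and $\epsilon_2$ acts on it by a translation. So $T/\iota$ has no odd part, which means that $\iota=-1$ on the odd part of $T$. The other transpositions are conjugate to $\iota$.

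(b) \emph{$\iota$ acts trivially on the odd part of $C'$.} Indeed, $\iota\epsilon_1$ sends $(e^3,\delta)$ to $(-e^{-3},\delta)$. So $C'/\iota\epsilon_1$ is the torus with coordinate $\delta$, and it has no odd part.

By (a), the odd parts of the sheaves $R^i(B\to C')_*\Z/3$ are constant, and $\iota$ acts by $-1$ on their fibers. By (b) and the Leray spectral sequence, $H^*(\Psi,\Z/3)=0$.

Similarly, $M(B)_\Q$ is the $\sigma$-invariant part of $M(C)_\Q\otimes M(T)_\Q$. By (a), its summand where $\epsilon_1=\epsilon_2=-1$ is $M(C')_\Q^{\rm odd}\otimes M(T)_\Q^{\rm odd}$. On this summand $\iota=-1$, by (a) and (b). Thus $\Psi_\Q=0$ and $\Phi_\Q=0$. Morphism groups of geometric motives commute with $\otimes\,\Q$, so the identity of $\Phi$ is torsion.
\end{proof}

\begin{lem}\label{lem:gysin}
We have $\widetilde H^*(X,\Z/3)=0$, and there are exact sequences
\[
0\longrightarrow H^{a-2,b-1}(\Phi)/3\longrightarrow \widetilde H^{a,b}(X)\longrightarrow H^{a-1,b-1}(\Phi)[3]\longrightarrow 0 .
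\]
\end{lem}

\begin{proof}
Let $H$ be either motivic cohomology or singular cohomology mod $3$. The divisors $D_q=\{q=0\}$ and $D_w=\{w=0\}$ of $\Sigma'$ are both isomorphic to $\Gamma\times\aone$. They give $A$-equivariant Gysin maps
\[
i_q,\ i_w:\ H(B\times\Gamma)^-\longrightarrow H(B\times\Sigma')^-,
\]
which raise the degree by $2$ and the weight by $1$. We have $\Sigma'\setminus D_q\cong\A^2\times\gm$, with coordinates $p,r,q$. So $H(B\times(\Sigma'\setminus D_q))^-=0$, and $i_q$ is an isomorphism.

The projection $(p,r):\Sigma'\to\A^2$ is flat, and it pulls the divisor $\Gamma$ back to $3D_q+D_w$. Therefore $3i_q+i_w$ factors through $H(B\times\A^2)^-=0$, that is, $i_w=-3i_q$.

By Lemma \ref{lem:open} and \eqref{eq:quot}, $\widetilde H(X)$ is the $A$-invariant part of $H(B\times\Sigma)^-$. The Gysin sequence for $\Sigma=\Sigma'\setminus D_w$ thus yields a long exact sequence
\[
\cdots\longrightarrow H^{a-2,b-1}(\Phi)\xrightarrow{\ -3\ }H^{a-2,b-1}(\Phi)\longrightarrow\widetilde H^{a,b}(X)\longrightarrow H^{a-1,b-1}(\Phi)\xrightarrow{\ -3\ }\cdots
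\]
and its analogue in singular cohomology. In the latter, the terms involving $\Phi$ vanish by Lemma \ref{lem:phi}.
\end{proof}

\subsubsection*{Contractibility}
\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
The map $X^\circ\to U$ is the pull-back by $F$ of the Milnor fibration of $P^2+Q^3+R^n$ over $\cplx^*$. By the theorem of Brieskorn and Pham (\cite{Mi} \S 9), the fiber has the homotopy type of a wedge of $2$-spheres. Moreover, each eigenvalue of the monodromy $h$ on $H^2$ is the product of $-1$, a primitive cube root of unity and a primitive $n$-th root of unity.

In particular $\pi_1(X^\circ)=\pi_1(U)$. This group is normally generated by small loops around the components of $Z$. As $\pi$ is smooth and surjective, it has local analytic sections, so these loops lift to loops that bound discs in $X$. Since $\pi_1(X^\circ)\to\pi_1(X)$ is onto, $X$ is simply connected.

Let $\ell\neq 3$ be a prime, and let $L$ be the local system $R^2\pi_*\Z/\ell$ on $U$. Give $s,t,u,v$ the weights $2,3,-1,-2$. Then $N$ has weight $0$ and $F$ has weight $10n$. Transport around the orbits of the resulting circle action is an automorphism of $L$, equal to $h^{10n}$ on each stalk. This automorphism acts as the identity on $H^*(U,L)$, by homotopy invariance. On the other hand, the complex eigenvalues of $h^{10n}$ are primitive cube roots of unity. So $\det(h^{10n}-1)$ is a power of $3$, and $h^{10n}-1$ is invertible on $L$. It follows that $H^*(U,L)=0$, whence $\widetilde H^*(X,\Z/\ell)=0$ by Lemma \ref{lem:open}.

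Lemma \ref{lem:gysin} gives the same vanishing for $\ell=3$. The integral homology of $X$ is finitely generated, so $X$ is acyclic. By the theorems of Hurewicz and Whitehead, it is contractible.

Finally, $\Sigma$ is equivariantly birational to the linear representation of $A$ with coordinates $p,q,r$, and $A$ acts faithfully on $B$. By \eqref{eq:quot} and Hilbert's Theorem 90, $X$ is birational to $(B/A)\times\A^3$ and $U$ is birational to $(B/A)\times\aone$. So $X$ is birational to $U\times\A^2$.
\end{proof}

\section{An unramified class of degree four}\label{s:unramified}
Our goal in this section is the following statement.

\begin{prop}\label{prop:unramified}
The $\FF_3$-vector space $H^4_{nr}(\Phi,\Z/3)$ has dimension at least $c$.
\end{prop}

We extend coefficients to $k=\overline{\FF}_3$. Let $W$ be the ring of Witt vectors of $k$, and identify $\cplx$, as an abstract field, with an algebraic closure of $W[1/3]$. Let $\overline W\subset\cplx$ be the valuation ring, normalized by $\val(3)=1$. Reduction identifies $\mu_m(\cplx)$ with $\mu_m(k)$. If $\mu_m$ acts by pull-back on a vector space $V$ over $\cplx$ or $k$, we write $V_i$ for the subspace on which each $g$ acts by $g^i$.

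Fix an odd integer $j$ with $0<9j<m$. Note that $j$ is prime to $m$.

\subsubsection*{Three curves}
Let $\overline\Gamma$ be the smooth completion of $\Gamma$, and let $D_1,D_2$ be the smooth projective curves
\[
D_1:\ \nu_1^m=\xi^2(1-\xi),\qquad D_2:\ \nu_2^m=\eta(1-\eta),
\]
on which $\mu_m$ acts by scaling $\nu_1$ and $\nu_2$. All three are tame cyclic covers of the line branched at three points. They have smooth proper models over $W$ to which the action extends. Each faithful character of $\mu_m$ occurs exactly once in $H^1$ of each curve.

For $i$ odd with $0<3i<m$, the forms
\[
\xi\,d\xi/\nu_1^{m-i},\qquad d\eta/\nu_2^{m-i},\qquad r^{(n-i-2)/2}\,dr/p
\]
are holomorphic, as one checks at the branch points. Consequently
\begin{equation}\label{eq:holo}
H^0(D_1,\Omega^1)_i,\quad H^0(D_2,\Omega^1)_i,\quad H^0(\overline\Gamma,\Omega^1)_{-i}\quad\text{are non-zero for } i=j \text{ and } i=3j .
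\end{equation}
Choose generators $\chi_1\in H^1(D_1,k)_j$, $\chi_2\in H^1(D_2,k)_j$ and $\gamma\in H^1(\overline\Gamma,k)_{-j}$.

\subsubsection*{Non-vanishing at the generic point}
Let $\mathscr Y$ be smooth and proper over $W$ with connected fibers, and let $E$ be the function field of $\mathscr Y_\cplx$. Let $O\subset E$ be the local ring of $\mathscr Y_{\overline W}$ at the generic point of the special fiber. Then $\Omega^1_{O/\overline W}$ is free. Also $E^*=\cplx^*\cdot O^*$, because $O$ is a union of discrete valuation rings whose uniformizers are constants. Hence the map $\dlog:K_d^M(E)\to\Omega^d_{E/\cplx}$ takes values in $\Omega^d_{O/\overline W}$. By the norm residue theorem it induces a $k$-linear map
\[
\dlog:\ H^d(E,k)\longrightarrow\Omega^d_{O/\overline W}/3,
\]
which takes cup products to wedge products.

The next lemma is an estimate for the Hodge--Tate map, of a type familiar from the theory of canonical subgroups (cf.\ \cite{Fa}).

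\begin{lem}\label{lem:estimate}
Let $\mathscr D$ be a smooth proper curve over $W$ with connected fibers and with an action of $\mu_m$, and put $D=\mathscr D_\cplx$. Assume that each faithful character occurs exactly once in $H^1(D,\cplx)$. Let $i$ be prime to $m$, and assume that $H^0(D,\Omega^1)_i$ and $H^0(D,\Omega^1)_{3i}$ are non-zero. If $\chi$ generates $H^1(D,k)_i$, then
\[
\dlog\chi=\varpi\theta,
\]
where $\theta$ generates $\Omega^1_{O/\overline W}/3$ and $\varpi\in\overline W$ satisfies $\val(\varpi)\leq 1/6$.
\end{lem}

\begin{proof}
Since $m$ is prime to $3$, multiplicities of characters are unchanged by reduction. Let $J={\rm Pic}^0_{\mathscr D/W}$, so that $H^1(D,\Z/3)=J[3](\overline W)$. Let $\FF$ be the simple factor of $\FF_3[\mu_m]$ through which the character $g\mapsto g^i\in k$ factors, and let $3^f$ be its order. The character embeds $\FF$ in $k$. The corresponding summand $G$ of $J[3]$ is a finite flat scheme in one-dimensional $\FF$-vector spaces.

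By Raynaud's classification (\cite{Ra} \S\S 1.4--1.5),
\[
G=\Spec W[Y_a:\ a\in\Z/f]\big/(Y_a^3-d_aY_{a+1}),\qquad 0\leq\val(d_a)\leq 1 .
\]
Here $Y_a$ generates the eigenspace of the augmentation ideal on which $\FF^*$ acts by the $3^a$-th power of the Teichm\"uller character. The tangent space of $G_k$ lies in $H^1(\mathscr D_k,\OO)$. The character $3i$ does not occur there, since its only occurrence is in $H^0(\Omega^1)$. So $Y_1$ vanishes in the cotangent space of $G_k$, which means that $d_0$ is a unit.

Take a non-zero point $\mathbf x\in G(\overline W)$, and put $v_a=\val Y_a(\mathbf x)$. These numbers are finite and satisfy $3v_a\leq 1+v_{a+1}$. So the largest of them is at most $1/2$, and
\begin{equation}\label{eq:sixth}
v_0=v_1/3\leq 1/6 .
\end{equation}

We now relate $Y_0$ to $\dlog$. Line bundles with connection on $\mathscr D_k$ form the universal vector extension of $J_k$, whose vector part is $V=H^0(\mathscr D_k,\Omega^1)$ (see \cite{MM}). Multiplication by $3$ on this extension gives an equivariant connecting homomorphism $\partial$ from the group scheme $J_k[3]$ to the vector group $V$. It has the following description, over any $k$-algebra. Suppose a trivialization of $\mathcal L^{3}$ is given and $\mathbf s$ is a local generator of $\mathcal L$. Then $\partial(\mathcal L)=\pm\dlog(\mathbf s^3)$, since $\mathbf s^3$ is horizontal for the cube of any connection on $\mathcal L$. In characteristic zero, the function $\mathbf s^3$ represents the Kummer class of $\mathcal L$. Applying the description over $\overline W/3$, we find that $\dlog\mathbf x=\pm\partial(\mathbf x\bmod 3)$.

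Let $\theta$ be a basis of $V_i$; it generates $\Omega^1$ at the generic point of $\mathscr D_k$. Let $\varphi:V\to k$ be the coefficient of $\theta$ in the eigenspace decomposition. We claim that $\varphi\partial\neq0$. Otherwise, on the extension of $J_k$ by $\mathbb G_a$ obtained by pushing out along $\varphi$, multiplication by $3$ would factor through $J_k/J_k[3]\cong J_k$. This would split the extension, contrary to universality.

The homomorphism $\varphi\partial:J_k[3]\to\mathbb G_a$ transforms under $\mu_m$ by the character $i$. So it vanishes on the summands other than $G_k$, and it is $\FF$-linear on $G_k$. It is therefore a non-zero multiple of $Y_0$. Thus the class $\sum_{g}g^{-i}\otimes g^*\mathbf x\in H^1(D,k)_i$ has $\dlog$ equal to a unit times $Y_0(\mathbf x)\theta$. By \eqref{eq:sixth} this is non-zero modulo $3$, so the class generates $H^1(D,k)_i$, and the lemma follows.
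\end{proof}

\begin{cor}\label{cor:product}
The external product $\chi_1\times\chi_1\times\chi_2\times\gamma$ is non-zero at the generic point of $D_1\times D_1\times D_2\times\overline\Gamma$.
\end{cor}

\begin{proof}
By \eqref{eq:holo}, Lemma \ref{lem:estimate} applies to all four factors. So $\dlog$ of the product is a generator of $\Omega^4_{O/\overline W}/3$ multiplied by a constant of valuation at most $4/6<1$.
\end{proof}

\subsubsection*{Classes on $C$ and on $T$}
Put $e_1=e-e^{-1}$ and $\xi=1+e_1^2/3$. On $C$ we have $\delta^n=e_1(e_1^2+3)$, hence $\delta^m=-27\,\xi^2(1-\xi)$. Taking for $\nu_1$ a constant multiple of $\delta$, we get a $\mu_m$-equivariant map $C\to D_1$. It has degree $2$ and is invariant under $\iota\epsilon_1$. Let $\alpha\in H^1(C,k)_j$ be the pull-back of $\chi_1$. As $j$ is odd, $\iota^*\alpha=-\alpha$.

On $T$, write $x_1=3(1-\xi)$, $x_2=3\xi\eta$ and $x_3=3\xi(1-\eta)$. Then $\nu^m=27\,\xi^2(1-\xi)\,\eta(1-\eta)$. So $T$ is the quotient of $D_1^\circ\times D_2^\circ$ by the antidiagonal $\mu_m$, where $D_i^\circ$ is the part of $D_i$ over $\aone\setminus\{0,1\}$. By the K\"unneth formula, $H^*(T,k)_j$ is one-dimensional. It is spanned by the class $\omega\in H^2(T,k)$ that pulls back to $\chi_1\times\chi_2$. By fact (a) in the proof of Lemma \ref{lem:phi}, $\sigma^*\omega=\omega$ and $\iota^*\omega=-\omega$.

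Restriction to a quadratic extension is injective on cohomology mod $3$. So Corollary \ref{cor:product} gives
\begin{equation}\label{eq:nonzero}
\alpha\times\omega\times\gamma\neq 0\quad\text{in } H^4(\cplx(C\times T\times\Gamma),k).
\end{equation}
It remains to descend this class to an unramified class on $B\times\Gamma$. Let $\kappa\in H^1(C',k)$ be the class of the \'etale triple cover $\psi:C\to C'$.

\begin{lem}\label{lem:brauer}
There is a class $\beta\in H^2(\cplx(C'\times\Gamma),k)$ that pulls back to $\alpha\times\gamma$. Its residue along any prime divisor of $C'\times\Gamma$ is a multiple of the restriction of $\kappa$.
\end{lem}

\begin{proof}
The trace $\psi_*\alpha$ lies in the odd part of $H^1(C',k)$, and $\iota$ acts on it by $-1$. By fact (b) in the proof of Lemma \ref{lem:phi}, $\psi_*\alpha=0$.

Since $H^*(C,k)_j$ is concentrated in degree $1$, the Hochschild--Serre spectral sequence gives
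\[
H^1(\langle\sigma\rangle,H^1(C,k)_j)=H^2(C',k)_j=0 .
\]
Hence $\alpha=(\sigma^*-1)\alpha_1$ for some $\alpha_1\in H^1(C,k)_j$. In characteristic $3$ we have $(\sigma^*-1)^2=\psi^*\psi_*$, so
\[
(\sigma^*-1)\alpha=\psi^*\alpha_2,\qquad \alpha_2=\psi_*\alpha_1\in H^1(C',k)_j .
\]
By (b) again, $\alpha_2$ comes from $C'/\iota$. We have $(e^3+e^{-3})^2=\delta^{2n}+4$. So the functions $p=(e^3+e^{-3})/2$ and $r=(-1/4)^{1/n}\delta^2$ identify $C'/\iota$ equivariantly with $\Gamma\cap\{r\neq0\}$. Only characters of order $\leq 2$ occur in the permutation representation on the three punctures of this curve. Thus $\alpha_2$ comes from $H^1(\overline\Gamma,k)_j$.

Now $H^1(\overline\Gamma,k)_j\otimes H^1(\overline\Gamma,k)_{-j}$ is spanned by an eigencomponent, for $\mu_m\times\mu_m$, of the class of the diagonal. This component is a combination of classes of graphs, so it vanishes at the generic point. Therefore $\alpha_2\times\gamma$ vanishes at the generic point of $C'\times\Gamma$.

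Put $K=\cplx(C'\times\Gamma)$ and $K'=\cplx(C\times\Gamma)$. We have shown that $\alpha\times\gamma\in H^2(K',k)$ is $\sigma$-invariant and has corestriction zero. It is then a $k$-linear combination of classes in $\Br(K')[3]$ with the same two properties. Since $K'/K$ is cyclic, $H^3(\langle\sigma\rangle,K'^*)\cong H^1(\langle\sigma\rangle,K'^*)=0$, and so every invariant Brauer class is the restriction of some $\beta'\in\Br(K)$. The corestriction of that class is $3\beta'$. If it vanishes, then $\beta'$ lies in $H^2(K,\Z/3)$. This proves that $\beta$ exists.

The class $\alpha\times\gamma$ is unramified on $C\times\Gamma$, and $\psi$ is \'etale. So each residue of $\beta$ is killed by the triple cover, and is therefore a multiple of $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unramified}]
The space $H^*(T,k)_j$ is concentrated in degree $2$ and is fixed by $\sigma$. So $\omega$ lifts to a class $\omega'$ in the equivariant cohomology group $H^2_{\langle\sigma\rangle}(T,k)$. We also write $\omega'$ for its pull-back along $B\to[T/\langle\sigma\rangle]$. On $B$, the class $\kappa$ is pulled back from $[T/\langle\sigma\rangle]$ as well.

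Choose a dense invariant affine open subset $T_0\subset T$ on which $\sigma$ acts freely. Then $T_0/\langle\sigma\rangle$ is an affine surface, so its $H^3$ vanishes. Hence $\kappa\cup\omega'$ vanishes on the open subset $B_0=(C\times T_0)/\langle\sigma\rangle$ of $B$. Note that $B_0$ is dense in every fiber of $B\to C'$.

Consider the class
\[
\Theta_j=\beta\cup\omega'\in H^4(\cplx(B\times\Gamma),k).
\]
The map $B\times\Gamma\to C'\times\Gamma$ is smooth with connected fibers. So $\Theta_j$ can ramify only along the preimage of a prime divisor of $C'\times\Gamma$. By Lemma \ref{lem:brauer}, its residue there is a multiple of $\kappa\cup\omega'$. The preimage meets $B_0\times\Gamma$, so the residue is zero. Thus $\Theta_j\in H^4_{nr}(B\times\Gamma,k)$.

The pull-back of $\Theta_j$ to $\cplx(C\times T\times\Gamma)$ is the non-zero class \eqref{eq:nonzero}. On that class $\iota$ acts by $(-1)^2$, the element $(g_1,g_2)$ acts by $g_1^jg_2^j(g_1g_2)^{-j}=1$, and $\epsilon$ acts by $-1$. So the projection of $\Theta_j$ to $H^4_{nr}(\Phi,k)$ has the same pull-back. For the $c$ values of $j$, these pull-backs lie in different eigenspaces for $\mu_m$ acting on $\Gamma$ alone. They are therefore linearly independent.
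\end{proof}

\section{From cycles to vector bundles}\label{s:bundles}

\begin{lem}\label{lem:groups}
The groups $H^{7,4}(X)$ and $H^{8,4}(X)$ are $\FF_3$-vector spaces of dimension at least $c$. Moreover, $\widetilde H^{a,b}(X)=0$ for $b\leq 3$, $H^{10,5}(X)=0$, and the integral Chow group $CH^6(X)$ vanishes.
\end{lem}

\begin{proof}
By Lemma \ref{lem:phi}, $H^{a,b}(\Phi,\Z/3)=0$ for $a\leq b+1$. So $H^{a,b}(\Phi)$ has no $3$-torsion for $a\leq b+2$. Being killed by a power of $3$, it vanishes in that range. In particular $H^{5,3}(\Phi)=0$, and $H^{a,b}(\Phi)=0$ for all $a$ when $b\leq2$.

By \eqref{eq:BL} and Lemma \ref{lem:phi}, $H^4_{nr}(\Phi,\Z/3)$ injects into $H^{5,3}(\Phi,\Z/3)=H^{6,3}(\Phi)[3]$. By Proposition \ref{prop:unramified}, this last group has dimension at least $c$. A group of bounded exponent is a direct sum of cyclic groups, so $H^{6,3}(\Phi)/3$ has the same dimension. Lemma \ref{lem:gysin} now gives the vanishing in weights $\leq3$, together with
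\[
H^{7,4}(X)\cong H^{6,3}(\Phi)[3],\qquad H^{8,4}(X)\cong H^{6,3}(\Phi)/3,\qquad H^{10,5}(X)\cong H^{8,4}(\Phi)/3 .
\]
The last group is zero, because $CH_0$ of the affine variety $B\times\Gamma$ is divisible.

Finally, the reduced fibers of $(p,r):\Sigma\to\A^2$ are copies of $\gm$, and $X\setminus X^\circ$ is covered by affine planes. So every point of $X$ lies on a rational affine curve, and $CH_0(X)=0$.
\end{proof}

\subsubsection*{Bundles that are not stably trivial}
\begin{proof}[Proof of Theorem \ref{thm:main} (ii), (iii)]
Consider the spectral sequence from motivic cohomology to K-theory \cite{FS}, reduced and tensored with $\Z_{(3)}$. No differential leaves $H^{8,4}(X)$. Those that enter it come from weights $\leq3$, where the groups vanish by Lemma \ref{lem:groups}. The other groups $\widetilde H^{2b,b}(X)$ vanish too. So $H^{8,4}(X)\cong\widetilde K_0(X)\otimes\Z_{(3)}$, which proves (ii).

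Each element of this $\FF_3$-vector space is the image of a class $\mathbf k\in K_0(X)$ supported in codimension $4$. Such a class has $c_1=c_2=c_3=0$, and so $c_5(a\mathbf k)=a\,c_5(\mathbf k)$ for $a\in\Z$. Since $CH^5(X)\otimes\Z_{(3)}=0$, we can multiply $\mathbf k$ by an integer $\equiv1\pmod 3$ to arrange that $c_5(\mathbf k)=0$.

By Serre's splitting theorem, $\mathbf k+6$ is the class of a bundle of rank $6$. On a smooth complex affine variety of dimension $d$, a bundle of rank $d$ or $d-1$ whose top Chern class vanishes splits off a trivial line bundle. This is due to Murthy \cite{Mu} in rank $d$, and to Asok, Bachmann and Hopkins (\cite{ABH} Theorem 7.1.1) in rank $d-1$. As $c_6(\mathbf k)=c_5(\mathbf k)=0$, the class $\mathbf k+4$ is represented by a bundle of rank $4$. Adding trivial summands gives (iii).
\end{proof}

\subsubsection*{Bundles of ranks two and three}
A unimodular row of length $4$ on $X$ is a morphism $\mathbf v:X\to\A^4\setminus0$. Let $\rho$ be the generator of $H^{7,4}(\A^4\setminus 0,\Z)$.

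\begin{lem}\label{lem:row}
Every element of $H^{7,4}(X,\Z)/3$ has the form $\mathbf v^*\rho$ for a unimodular row $\mathbf v$.
\end{lem}

\begin{proof}
Since $X$ is smooth and affine, every $\aone$-homotopy class of maps $X\to\A^4\setminus0$ contains a morphism (\cite{Mo}, \cite{AHW2}). The space $\A^4\setminus 0$ is $\aone$-$2$-connected, with $\pi_3=\K^{MW}_4$ \cite{Mo}. By its Postnikov tower, a class in $H^3(X,\K_4^{MW})$ comes from a map $X\to\A^4\setminus0$ as soon as two obstructions vanish. They lie in $H^5(X,\pi_4)$ and $H^6(X,\pi_5)$; all sheaf cohomology in this proof is Nisnevich cohomology.

For any strictly $\aone$-invariant sheaf $\mathbf M$, the Rost--Schmid complex \cite{Mo} shows that $H^6(X,\mathbf M)$ is a quotient of $H^6(X,\K_6^{MW})\otimes\mathbf M_{-6}(\cplx)$. Over $\cplx$ we have $H^6(X,\K_6^{MW})=CH^6(X)$, which is zero. So the second obstruction vanishes.

By \cite{ABH} Theorem 7.2.1, there is an exact sequence
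\[
0\longrightarrow\K_6^M/24\longrightarrow\pi_4\longrightarrow\mathbf{GW}^4_5 .
\]
The norm residue theorem and the Bloch--Ogus spectral sequence identify $H^5(X,\K_6^M/24)$ with $H^{11}(X(\cplx),\Z/24)=0$. The fifth contraction of $\mathbf{GW}^4_5$ is $\mathbf{GW}^3_0$, whose value on fields is $\Z/2$ (see \cite{AF}). Contraction is exact, so $H^5$ of the image of $\pi_4$ in $\mathbf{GW}^4_5$ is killed by $2$. Hence $H^5(X,\pi_4)$ is killed by $2$.

The first obstruction is an additive function of the class, because the smash square of the Eilenberg--MacLane space $K(\K_4^{MW},3)$ is $5$-connected. So every element of $2H^3(X,\K_4^{MW})$ comes from a unimodular row.

Finally, $H^{7,4}(X,\Z)=H^3(X,\K_4^M)$. The composite of the hyperbolic map $\K_4^M\to\K_4^{MW}$ with the projection to $\K_4^M$ is multiplication by $2$. Thus $4$ times any element of $H^{7,4}(X,\Z)$ has the form $\mathbf v^*\rho$, and $4\equiv1\pmod 3$.
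\end{proof}

The use of Steenrod operations in the following argument goes back to Mich\`ele Raynaud \cite{Ra2}.

\begin{proof}[Proof of Theorem \ref{thm:main} (iv)]
For a unimodular row $\mathbf v=(v_1,\dots,v_4)$, let $\mathcal P_{\mathbf v}$ be the kernel of $\mathbf v:\OO_X^4\to\OO_X$. This is a stably trivial bundle of rank $3$. It has the nowhere vanishing section $(-v_2,v_1,-v_4,v_3)$. Since $X$ is affine, $\mathcal P_{\mathbf v}\cong\mathcal E_{\mathbf v}\oplus\OO_X$ with $\mathcal E_{\mathbf v}$ of rank $2$.

The group $H^{7,4}(X,\Z)/3$ injects into $H^{7,4}(X,\Z/3)$. By Lemmas \ref{lem:groups} and \ref{lem:row}, it therefore suffices to show that the isomorphism class of $\mathcal P_{\mathbf v}$ determines $\mathbf v^*\rho\in H^{7,4}(X,\Z/3)$.

If $\mathcal P_{\mathbf v}\cong\mathcal P_{\mathbf v'}$, then $\mathbf v'=\mathbf v\mathbf g$ for some $\mathbf g:X\to GL_4$. The mod $3$ motivic cohomology of $GL_4$ has generators $\rho_i$ of bidegree $(2i-1,i)$. The class $\rho_4$ is the pull-back of $\rho$ under an orbit map, and $\rho_4=\pm P^1\rho_2$, where $P^1$ is the first reduced power (\cite{Wi} Theorems 19 and 21). By the K\"unneth formula, the action map $(\A^4\setminus0)\times GL_4\to\A^4\setminus0$ pulls $\rho$ back to $\rho\times1+1\times\rho_4$. Therefore
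\[
\mathbf v'^*\rho-\mathbf v^*\rho=\pm P^1(\mathbf g^*\rho_2).
\]
But $\mathbf g^*\rho_2$ lies in $H^{3,2}(X,\Z/3)$, which injects into $H^3(X,\Z/3)=0$.
\end{proof}

\section{Some comments on the examples and on lower dimensions}

\begin{rem}
Since $CH^4(X_n)\neq0$, the motive of $X_n$ is not that of a point. So no $\mathbb P^1$-suspension of $X_n$ is $\aone$-contractible; see \cite{AO} for the question of whether topological contractibility implies such stable contractibility. The examples also show that the theorem of Liu and Roy on rational threefolds does not extend to rational varieties of dimension $\geq 6$.
\end{rem}

\begin{rem}
At the prime $3$ the construction already works in dimension five. Let $X'$ be the smooth fivefold $X_n\cap\{y=0\}$. Over $U$ it equals $(B\times\gm\times\Gamma)/A$, and the proof of Lemma \ref{lem:open} identifies its reduced $3$-local cohomology with that of $\Phi\otimes M(\gm)$. Hence $\widetilde H^*(X',\Z/3)=0$, while $CH^3(X')$ has non-zero $3$-torsion. We do not claim that $X'$ is contractible: the term $Q^3$ is what made the homology of $X_n$ vanish at the other primes.
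\end{rem}

\end{document}
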